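\documentclass{article}
\usepackage{fullpage,amsmath,amssymb,amsthm,algorithm,algorithmic,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\DeclareMathOperator{\Ld}{Ldim}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\stage}{stage}
\newcommand{\eps}{\varepsilon}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\Yes}{\mathcal{D}_{\mathrm{sat}}}
\newcommand{\No}{\mathcal{D}_{\mathrm{unsat}}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\menuabort}{\textsc{MenuAbort}}
\newcommand{\plant}{\textsc{Plant}}

\title{Online Learning Without Computing the Littlestone Dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
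\maketitle

\begin{abstract}
We study a learner who is handed a concept class as a Boolean matrix with $N$ entries, and who must predict online the labels that an unknown row gives to adversarially chosen columns. With unlimited time, the number of mistakes required is the Littlestone dimension $d$ of the class. How many mistakes are required if the learner must run in polynomial time? The known upper bounds were $\log N$ and $2^{O(d)}$, and it was open whether $\poly(d)$, or even $O(d)$, mistakes suffice.

We show that the worst-case answer is, up to lower-order factors, the \emph{dual VC dimension} $d^*$. We give a deterministic polynomial-time learner that makes $O(d^3d^*)$ mistakes, which is always $O(d^3 2^d)$. Conversely, under the non-uniform Exponential Time Hypothesis, we show that every polynomial-time learner makes $(\log N)^{1-\eps}$ mistakes on some classes with $d\le\poly(\log\log N)$. Hence no such learner guarantees $\poly(d)$ mistakes, nor $\poly(d)\cdot(d^*)^{1-\eps}$. Our learner is built from menus and abortable algorithms, loosely resembling an approach recently developed for playing repeated games against unknown opponents.
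\end{abstract}

\section{Introduction}

How much accuracy must an online learner give up in order to run in polynomial time? We ask this in the most basic model available. The learner sees the entire concept class, written out as a table. An adversary picks a concept and presents points one at a time, and the learner tries to predict each label before it is revealed.

One approach is to play this game optimally. Littlestone \cite{Lit88} showed that its value is a combinatorial parameter $d$, now called the Littlestone dimension, and gave an algorithm that makes at most $d$ mistakes. That algorithm computes the dimension of subclasses in every round, which takes time $N^{O(d)}$ on a table with $N$ entries. There is little hope of speeding this up, since exactly optimal play is as hard as computing $d$ \cite{FL98}, and $d$ is hard even to approximate \cite{MR17,Man23}.

A second approach is to make no attempt to look ahead. Voting among the concepts that are still consistent gives at most $\log N$ mistakes. More elaborate votes give $2^{O(d)}$ mistakes \cite{AADDF23,KS24}. These learners are fast, but their guarantees can be exponentially worse than $d$.

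The hardness of approximating $d$ does not tell us where in this range the truth lies, because a learner can attain a value that it cannot compute. A striking instance is due to Arunachaleswaran, Collina and Schneider \cite{ACS24}. Their learner commits to a \emph{menu} of outcomes whose feasibility is NP-hard to check. It optimistically plays as though the menu were feasible, and \emph{aborts} if the opponent's play proves otherwise. Every abort supplies a certificate that lets it revise the menu, and only a few revisions are ever needed. It is natural to hope that an online learner could likewise come close to $d$ mistakes by leaving the hard computation to the adversary. We determine how far this is possible.

\subsection{Our Results}

Let $d^*$ be the dual VC dimension of the class: the largest number of concepts that the points label in all possible ways. It always satisfies $d^*\le\log N$ and $d^*<2^{d+1}$. We prove the following.

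\begin{enumerate}
\item There is a deterministic polynomial-time learner that makes $O(d^3d^*)$ mistakes (Theorem~\ref{thm:upper}). It needs to know neither parameter. In terms of $d$ alone this is $O(d^32^d)$, improving the $O(256^d)$ bound of \cite{KS24}. It is $\poly(d)$ whenever $d^*\le\poly(d)$.

\item Under the non-uniform Exponential Time Hypothesis (ETH), for every $\eps>0$, every polynomial-time learner makes $(\log N)^{1-\eps}$ expected mistakes on some classes with $d\le(\log\log N)^{O(1/\eps)}$ (Theorem~\ref{thm:lower}). This holds for randomized learners and oblivious adversaries.

\item Consequently, under the same hypothesis, no polynomial-time learner guarantees $\poly(d)$ mistakes, or even $2^{d^{\alpha}}$ for a certain absolute constant $\alpha>0$. Moreover, the exponent of $d^*$ in our upper bound cannot be lowered, whatever polynomial in $d$ we allow in exchange (Corollary~\ref{cor:lower}).
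\end{enumerate}

Our learner loosely resembles that of \cite{ACS24}. Instead of solving the game on the whole class, it summarizes the remaining concepts by a short menu of representative functions, with almost every concept assigned to one of them. It then plays optimally under the optimistic assumption that the adversary follows some item on the menu. If the assumption is refuted, the learner aborts. The refutation certifies that all but a tiny fraction of the concepts have been eliminated, and we build a new menu for the survivors. Longer menus make each abort more valuable but are harder to solve. The dual VC dimension determines how long a menu we can afford.

The lower bound turns the same exchange of certificates against the learner. We hide a path in a tree whose nodes hold 3-SAT formulas, satisfiable on the path and unsatisfiable elsewhere. The adversary repeatedly asks which way the path turns, and supplies each satisfying assignment only after the learner has had to guess. The difficulty is that the class must be written out in full, so a column cannot contain a whole assignment. We therefore let each column carry a small piece of an algebraically encoded assignment. Under an unsatisfiable formula, only a few pieces can be used together, which keeps the Littlestone dimension small.

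\subsection{Related Work}

The computational study of explicit classes goes back to Papadimitriou and Yannakakis \cite{PY96} for the VC dimension, and to Frances and Litman \cite{FL98} for mistake bounds. The latter showed that a polynomial-time learner with \emph{exactly} the optimal mistake bound would yield a polynomial-time algorithm for the Littlestone dimension. Manurangsi and Rubinstein \cite{MR17} proved that the dimension is hard to approximate, and Manurangsi \cite{Man23} ruled out $o(\log N)$-approximations under randomized Gap-ETH. These results concern the number $d$. A learner who cannot tell which of two subclasses has larger dimension loses only one mistake by guessing, and we know of no earlier result that rules out $O(d)$ mistakes. We do borrow from \cite{Man23} the idea of masking the entries of a class with a hard instance of a biclique problem.

Assos et al.\ \cite{AADDF23} and Kozachinskiy and Steifer \cite{KS24} study learners that see the class only through an oracle returning a consistent concept. They obtain $2^{O(d)}$ and $O(256^d)$ mistakes respectively, and \cite{KS24} prove that $3^d$ mistakes are necessary in that model. Their upper bounds apply to our setting. Their lower bound does not, and Theorem~\ref{thm:upper} goes below it. Blum \cite{Blu94} proved cryptographic hardness for mistake-bound learning, also by having the adversary release secrets one step too late. His classes are succinctly described and exponentially large, whereas our learner has time to read every entry.

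Our menus differ from those of \cite{ACS24}, which are convex sets of correlated strategy profiles. What we share with that paper is the pattern of assigning opponents to menu items and running an abortable learner against the menu. The items themselves are majority votes of the \emph{good sets} of Malliaris and Shelah \cite{MS14}, which Malliaris and Moran \cite{MM21} connected to online learning. Lemma~\ref{lem:menu} and the first part of Lemma~\ref{lem:inherit} are versions of arguments from that line of work. The dual VC dimension also appears in the work of Hanneke, Livni and Moran \cite{HLM21}, where it bounds the size of the majority votes that a near-optimal (inefficient) learner needs.

Finally, our encoding of assignments is a linear PCP \cite{IKO07} that uses the divisibility test of Gennaro et al.\ \cite{GGPR13}. Its symbols are long vectors, as in recent work on parameterized inapproximability \cite{Lin21,GLRSW24}.

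\section{Model and Preliminaries}

\paragraph{Notation} Logarithms are base two, and $[n]=\{1,\dots,n\}$. We write $\one\{\cdot\}$ for the indicator of a condition. In asymptotic bounds, $d$ and $d^*$ are taken to be at least $1$.

\subsection{Online Learning}

A \emph{class} is a Boolean matrix whose rows $H$ are called \emph{concepts} and whose columns $X$ are called \emph{points}. We write $h(x)$ for an entry and $N=|H|\,|X|$ for the size. Rows and columns may repeat.

The learner receives the matrix, and the adversary secretly fixes a \emph{target} $h\in H$. In round $t$ the adversary presents $x_t\in X$, the learner predicts a bit, and the label $y_t=h(x_t)$ is revealed. A wrong prediction is a \emph{mistake}. The learner runs in \emph{polynomial time} if its first $t$ rounds take time $\poly(N,t)$. As in \cite{ACS24}, an \emph{abortable} learner is one that may also stop and return control to the algorithm that called it.

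\subsection{Littlestone and Dual VC Dimension}

For $S\subseteq H$, let $S_{x,y}=\{h\in S: h(x)=y\}$. The \emph{Littlestone dimension} is defined recursively. We set $\Ld(\emptyset)=-1$, and $\Ld(S)\ge0$ for nonempty $S$. For $e\ge1$,
\begin{equation}\label{eq:ldim}
\Ld(S)\ge e\iff \text{some $x$ has } \Ld(S_{x,0})\ge e-1 \text{ and } \Ld(S_{x,1})\ge e-1 .
\end{equation}
Equivalently, $S$ \emph{shatters} a complete binary tree of depth $e$ whose internal nodes are points: every root-to-leaf sequence of labels is realized by some concept in $S$. We write $d=\Ld(H)$.

\begin{theorem}[\cite{Lit88}]\label{thm:littlestone}
The least worst-case number of mistakes of a deterministic learner with unlimited time is $\Ld(H)$. The \emph{halving} learner, which predicts with the majority of the consistent concepts, makes at most $\log|H|$ mistakes.
\end{theorem}

The \emph{dual VC dimension} $d^*$ is the largest $m$ for which some $m$ rows display all $2^m$ patterns among the columns. Clearly $d^*\le\log|X|$. We use two more standard facts. First, $d^*<2^{d+1}$, by Assouad's bound \cite{Ass83} and the fact that the VC dimension is at most $d$. Second, by the Sauer--Shelah lemma \cite{Sau72}, any $m$ rows display at most $\sum_{i\le d^*}\binom mi\le(m+1)^{d^*}$ patterns.

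\subsection{Menus}

Let $\theta=2^{-j}$ for an integer $j\ge2$. A nonempty set $G\subseteq H$ is \emph{$\theta$-good} if, at every point, all but at most $\theta|G|$ of its members give the same label. We call the function that returns this label the \emph{vote} of $G$. It need not be a concept of $H$.

\begin{definition}
A \emph{$\theta$-menu} for $V\subseteq H$ is the list $\cM$ of votes of disjoint $\theta$-good subsets of $V$ that together contain all but at most $\theta|V|$ members of $V$. Each concept in one of these sets is \emph{assigned} to the vote of its set.
\end{definition}

A menu is itself a class on the points $X$. We write $P(\cM)$ for its number of distinct columns.

\subsection{Main Results}

We want to know the best mistake bound, as a function of $d$, $d^*$ and $N$, that a polynomial-time learner can guarantee. Any lower bound beyond $d$ needs a complexity assumption. Indeed, a shattered tree has at most $|H|$ leaves, so if $\mathrm{P}=\mathrm{NP}$ then optimal play takes polynomial time. Let $\Phi_n$ be the set of 3-CNF formulas with $n$ variables and $n$ clauses, each clause being an ordered triple of literals.

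\begin{assumption}[Non-uniform ETH]\label{ass:eth}
There is a $\delta>0$ such that, for infinitely many $n$, no Boolean circuit of size $2^{\delta n}$ decides satisfiability on $\Phi_n$.
\end{assumption}

By the sparsification lemma \cite{IPZ01} and padding, this follows from the usual statement that, for some $\delta'>0$, 3-SAT on $n$ variables has no circuit family of size $O(2^{\delta' n})$.

Section~\ref{sec:upper} presents our learner and makes no use of this assumption. Section~\ref{sec:lower} proves the lower bound. Two routine probabilistic arguments appear in Appendix~\ref{app:omitted}.

\section{A Polynomial-Time Learner}\label{sec:upper}

Our goal in this section is the following guarantee.

\begin{theorem}\label{thm:upper}
Algorithm~\ref{alg:main} is deterministic, runs in time $\poly(N)$ per round, and on every class makes at most
\[
d+\min\bigl\{\log|H|,\ 8(d+3)^3(d^*+1)\bigr\}
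\]
mistakes.
\end{theorem}

We first show that short menus exist and are no more complex than the class. We then describe an abortable learner for a single menu, and finally explain how to choose the menus.

\subsection{Constructing short menus}

\begin{lemma}\label{lem:menu}
Given a nonempty $V\subseteq H$ and $\theta=2^{-j}$, we can compute in time $\poly(N,j)$ a $\theta$-menu for $V$ with at most $\theta^{-(d+1)}$ items.
\end{lemma}
\begin{proof}
We first find a $\theta$-good subset of any nonempty $R\subseteq V$ with at least $\theta^d|R|$ members. Grow a binary tree of sets breadth-first from the root $R$. If a node $S$ is not $\theta$-good, some point splits it into two parts of size more than $\theta|S|$, and these become its children. Stop at the first $\theta$-good node. The leaves are disjoint and nonempty, so the tree has fewer than $2|R|$ nodes. If no node of depth at most $d$ were good, the splitting points would form a shattered tree of depth $d+1$. So the node we find has depth at most $d$, and size at least $\theta^d|R|$.

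Starting from $R=V$, remove such sets until $|R|\le\theta|V|$. After $\theta^{-(d+1)}$ removals we would have $|R|\le \exp(-1/\theta)|V|\le\theta|V|$, so there are at most this many.
\end{proof}

Although the items on a menu are not concepts, they inherit both dimensions from the class.

\begin{lemma}\label{lem:inherit}
Let $\cM$ be a $\theta$-menu with $m$ items.
\begin{enumerate}
\item If $e\le\Ld(\cM)$ and $e\theta<1$, then $e\le d$.
\item If $(4d^*+4)\theta\le1$, then $P(\cM)\le(m+1)^{2d^*+1}$.
\end{enumerate}
\end{lemma}
\begin{proof}
For the first claim, take a tree of depth $e$ shattered by $\cM$. Each branch is realized by the vote of some good set $G$. At most $e\theta|G|<|G|$ members of $G$ disagree with the vote somewhere on the branch, so some member realizes the branch. Thus $H$ shatters the tree.

For the second claim, by the Sauer--Shelah lemma it is enough to show that $\cM$ has dual VC dimension at most $2d^*+1$. Suppose instead that $s=2d^*+2$ items display all $2^s$ patterns, and fix one point for each pattern. Replace each of these items by a uniformly random member of its good set. The pattern at each fixed point is unchanged with probability at least $1-s\theta\ge1/2$. Hence some $s$ concepts display at least $2^{s-1}$ patterns. But they can display at most $\sum_{i\le d^*}\binom si<2^{s-1}$, a contradiction.
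\end{proof}

\subsection{An abortable learner for a menu}

We cannot know whether the adversary will behave like an item on the menu. We can nevertheless play as if it will, and make use of the evidence if it does not.

\begin{lemma}\label{lem:abort}
Let $\cM$ be a $\theta$-menu for $V$, and let $e=\Ld(\cM)$. There is an abortable learner $\menuabort(\cM)$ with the following properties on every sequence of labeled points.
\begin{itemize}
\item It runs in time $(2P(\cM))^{e+1}\poly(N)$ per round.
\item It makes at most $e+1$ mistakes, and at most $e$ if it never aborts.
\item If it aborts, then at most $(e+2)\theta|V|$ concepts of $V$ are consistent with the examples on which it erred.
\end{itemize}
\end{lemma}
\begin{proof}
We run Littlestone's optimal algorithm on the menu. Start with $S=\cM$. On a point $x$, predict a label $y$ that maximizes $\Ld(S_{x,y})$. After a mistake on an example $(x,y)$, replace $S$ by $S_{x,y}$, and abort if it is empty.

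By \eqref{eq:ldim}, the two sides of a point cannot both have dimension $\Ld(S)$. So each mistake lowers $\Ld(S)$, which gives the second property. The recursion \eqref{eq:ldim} needs to try only one point for each distinct column. It therefore tests whether a subset of $\cM$ has dimension at least $e'$ in time $(2P(\cM))^{e'}\poly(N)$. We only need $e'\le e+1$, which gives the first property.

Suppose that the learner aborts. Then the vote of each good set $G$ is wrong on one of the examples on which the learner erred. A member of $G$ consistent with that example disagrees with the vote there, so there are at most $\theta|G|$ such members. At most $\theta|V|$ concepts are unassigned. In total at most $2\theta|V|\le(e+2)\theta|V|$ concepts survive.
\end{proof}

\subsection{Choosing the menus}

A smaller $\theta$ eliminates more concepts per abort. Since we know neither $d$ nor $d^*$, we try every scale and keep the best one that fits our time budget. Let $\cM_j$ be the $2^{-j}$-menu given by Lemma~\ref{lem:menu}, and let $e_j=\Ld(\cM_j)$. We call the scale $j$ \emph{affordable} if $(2P(\cM_j))^{e_j+1}\le N$. To recognize this in polynomial time, test $\Ld(\cM_j)\ge e'$ for $e'=1,2,\dots$ as long as $(2P(\cM_j))^{e'}\le N$. The scale is affordable exactly when one of these tests fails, and the first failure reveals $e_j$. The \emph{rate} of an affordable scale is
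\[
\frac{j-\lceil\log(e_j+2)\rceil}{e_j+1}.
\]
By Lemma~\ref{lem:abort}, a run of $\menuabort(\cM_j)$ that aborts lowers $\log|V|$ by at least the numerator, at a cost of at most $e_j+1$ mistakes.

\begin{algorithm}[t]
\caption{Polynomial-Time Learner}\label{alg:main}
\begin{algorithmic}[1]
\STATE Set $V\gets H$.
\WHILE{true}
\STATE For each integer $2\le j\le\log N$, compute the menu $\cM_j$ for $V$, decide whether $j$ is affordable, and if so compute its rate.
\IF{some affordable scale has rate greater than $1$}
\STATE Run $\menuabort(\cM_j)$ until it aborts, for an affordable $j$ of largest rate.
\ELSE
\STATE Predict with the majority of $V$ until the first mistake.
\ENDIF
\STATE Remove from $V$ all concepts that are inconsistent with the examples seen so far.
\ENDWHILE
\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
The running time follows from Lemmas~\ref{lem:menu} and~\ref{lem:abort} and the definition of affordability. Call each pass through the loop a \emph{phase}. Give a phase that uses the majority the rate $1$, since it at least halves $V$ with one mistake. Let $\Gamma=(d+1)(d+2)(2d^*+2)$. We claim that every phase has rate at least
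\[
R=\max\Bigl\{1,\ \frac{\log N}{4(d+3)\Gamma}\Bigr\}.
\]
Every rate used is at least $1$, so we may assume that $\log N\ge4(d+3)\Gamma$. Put $j=\lfloor(\log N)/\Gamma\rfloor\ge d+3$ and $\theta=2^{-j}$. Then $(d+1)\theta<1$, and $(4d^*+4)\theta\le1$ because $d^*+1\le2^{d+1}$. Lemmas~\ref{lem:menu} and~\ref{lem:inherit} now give $e_j\le d$ and
\[
2P(\cM_j)\le2\bigl(\theta^{-(d+1)}+1\bigr)^{2d^*+1}\le\theta^{-(d+2)(2d^*+2)}.
\]
Hence $(2P(\cM_j))^{e_j+1}\le2^{j\Gamma}\le N$, and $j$ is affordable. Since $2\lceil\log(d+2)\rceil\le d+3\le j$, its rate is at least $j/(2(d+1))\ge(\log N)/(4(d+1)\Gamma)$. This proves the claim.

In a completed phase, $\log|V|$ falls by at least $R$ times the number of mistakes. The target is never removed from $V$. So the completed phases contribute at most
\[
\frac{\log|H|}{R}\le\min\{\log|H|,\ 4(d+3)\Gamma\}
\]
mistakes, and $4(d+3)\Gamma\le8(d+3)^3(d^*+1)$.

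It remains to count the mistakes in the last, unfinished phase. If it uses the majority, there are none. If it uses scale $j$, there are at most $e_j$. A positive rate implies $e_j2^{-j}<1$, so $e_j\le d$ by Lemma~\ref{lem:inherit}.
\end{proof}

The dual VC dimension enters this proof only through the number of distinct columns of a menu. It may look like an artifact of solving the menu by brute force. The next section shows that it is not.

\section{Hardness of Near-Optimal Learning}\label{sec:lower}

We now prove that efficient learners cannot do substantially better.

\begin{theorem}\label{thm:lower}
Suppose that Assumption~\ref{ass:eth} holds, and let $0<\eps\le1/2$. For every randomized polynomial-time learner there are classes of arbitrarily large size $N$ with
\[
d\le(\log\log N)^{25/\eps},
\]
each with a fixed target and a fixed sequence of points on which the learner makes at least $(\log N)^{1-\eps}$ mistakes in expectation.
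\end{theorem}

\begin{corollary}\label{cor:lower}
Under Assumption~\ref{ass:eth}, no randomized polynomial-time learner has an expected mistake bound of
\[
O\bigl(2^{d^{1/51}}\bigr),\qquad O\bigl(d^{C}(d^*)^{1-\eps}\bigr),\qquad\text{or}\qquad O\bigl(d^{C}(\log N)^{1-\eps}\bigr)
\]
for any constants $C\ge0$ and $0<\eps<1$.
\end{corollary}
\begin{proof}
For the first bound, apply Theorem~\ref{thm:lower} with parameter $1/2$. On the resulting classes, $2^{d^{1/51}}\le2^{(\log\log N)^{50/51}}=o(\sqrt{\log N})$. For the others, apply it with parameter $\eps/2$ and use $d^*\le\log N$. Both bounds are then $o((\log N)^{1-\eps/2})$.
\end{proof}

The construction has three ingredients. Points carry \emph{masks}, which are small subspaces derived from a formula. Concepts carry \emph{tags}, which are large subspaces, and a concept can label a point $1$ only if its tag contains the mask. Finally, we \emph{nest} the formulas, so that a point needs a mask from only a few of them. This keeps the number of columns small.

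Throughout, $n$ is a sufficiently large integer at which Assumption~\ref{ass:eth} applies, and
\[
\lambda=\lceil\log n\rceil,\qquad k=\lambda^2,\qquad \kappa=k+3k^3,\qquad r=4k^3=4\lambda^6 .
\]
Note that $\kappa\le r$. Let $\F$ be a field whose order $q$ is a power of two in $[2n,4n)$, so that $\log q\le2\lambda$. All masks and tags are subspaces of $W=\F^\kappa\times\F^n$. Put $b=\lceil n/k\rceil$ and $\cI=(\F^b)^3$. We regard $\F^b$ as a subspace of $\F^n$ by padding with zeros.

\subsection{Masks and tags}

Masks come in $n$ \emph{colors}, and the masks of each color are indexed by $\cI$. The next lemma says that a satisfying assignment lets us fit all the colors into $\kappa$ dimensions, and that otherwise very few fit.

\begin{lemma}\label{lem:masks}
For $\varphi\in\Phi_n$, $t\in[n]$ and $a\in\cI$, there is a subspace $m_\varphi(t,a)\subseteq W$, with a spanning set computable in time $\poly(n)$, such that the following hold.
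\begin{enumerate}
\item If $\varphi$ is satisfiable, there are a subspace $E_\varphi$ of dimension $\kappa$ and indices $a_1,\dots,a_n\in\cI$ with $m_\varphi(t,a_t)\subseteq E_\varphi$ for all $t$.
\item If $\varphi$ is unsatisfiable, every subspace of dimension at most $\kappa$ contains masks of fewer than $r$ colors.
\end{enumerate}
\end{lemma}
\begin{proof}
Split the variables into $k$ blocks of at most $b$ variables each. The \emph{type} of a clause is the triple $\iota=(\iota_1,\iota_2,\iota_3)\in[k]^3$ of blocks that contain its three variables. For $a=(a^1,a^2,a^3)\in\cI$, define $F_\iota(a)\in\F^n$ with one coordinate per clause. The coordinate is $0$ if the clause does not have type $\iota$. Otherwise it is $(1-\xi_1)(1-\xi_2)(1-\xi_3)$, where $\xi_s$ is the value of the $s$-th literal with its variable read from $a^s$. Here the negation of a value $u$ is $1-u$.

We claim that $\varphi$ is satisfiable if and only if some $w=(w_1,\dots,w_k)\in(\F^b)^k$ satisfies
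\begin{equation}\label{eq:sat}
F_\iota(w_{\iota_1},w_{\iota_2},w_{\iota_3})=0\quad\text{for all }\iota\in[k]^3 .
\end{equation}
A satisfying assignment clearly gives such a $w$. Conversely, \eqref{eq:sat} says that every clause has a literal of value $1$. Making a variable true exactly when its value is $1$ then satisfies $\varphi$.

Choose distinct field elements $\beta_\iota$ for $\iota\in[k]^3$ and $z_t$ for $t\in[n]$. Let $\Lambda_\iota$ be the Lagrange basis polynomials for the nodes $\beta_\iota$, which have degree $k^3-1$. Put
\[
Z(z)=\prod_\iota(z-\beta_\iota),\qquad F(z,a)=\sum_\iota\Lambda_\iota(z)F_\iota(a).
\]
For $w$ as above, define
\[
w^s(z)=\sum_\iota\Lambda_\iota(z)\,w_{\iota_s}\quad(s=1,2,3),\qquad R_w(z)=F\bigl(z,(w^1(z),w^2(z),w^3(z))\bigr).
\]
The vector polynomial $R_w$ has degree less than $4k^3$, and $R_w(\beta_\iota)$ is the left side of \eqref{eq:sat}. So \eqref{eq:sat} holds if and only if $R_w=Z\cdot Q$ for a vector polynomial $Q$ of degree less than $3k^3$.

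Name the standard basis of $\F^\kappa$ as $e_1,\dots,e_k,f_0,\dots,f_{3k^3-1}$, and let
\[
c_s(z)=\sum_\iota\Lambda_\iota(z)\,e_{\iota_s}\quad(s=1,2,3),\qquad c_4(z)=\sum_{j<3k^3}z^jf_j .
\]
We define $m_\varphi(t,a)$ as the span of the four vectors
\[
\bigl(c_1(z_t),a^1\bigr),\qquad\bigl(c_2(z_t),a^2\bigr),\qquad\bigl(c_3(z_t),a^3\bigr),\qquad\bigl(c_4(z_t),\,F(z_t,a)/Z(z_t)\bigr).
\]

Suppose that $\varphi$ is satisfiable, and take $w$ and $Q$ with $R_w=ZQ$. Let $\Pi:\F^\kappa\to\F^n$ be the linear map that sends $e_i$ to $w_i$, and $f_j$ to the coefficient of $z^j$ in $Q$. Its graph $E_\varphi$ has dimension $\kappa$. It contains $m_\varphi(t,a_t)$ for $a_t=(w^1(z_t),w^2(z_t),w^3(z_t))$.

Conversely, suppose that $\dim E\le\kappa$ and that $E$ contains $m_\varphi(t,a_t)$ for all $t$ in a set $T$ of $r$ colors. The coefficients of a vector polynomial of degree less than $r$ lie in the span of any $r$ of its values at distinct arguments. So the vectors $c_1(z_t)$, $t\in T$, span every $c_1(\beta_\iota)=e_{\iota_1}$, and the vectors $c_4(z_t)$ span every $f_j$. Thus $E$ projects onto $\F^\kappa$. Since $\dim E\le\kappa$, it is the graph of a linear map $\Pi$.

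Put $w_i=\Pi(e_i)$ and $Q(z)=\sum_jz^j\Pi(f_j)$. Each $w_i$ is a linear combination of the vectors $a_t^1$, so it lies in $\F^b$. For $t\in T$, the inclusion $m_\varphi(t,a_t)\subseteq E$ says that $a_t^s=w^s(z_t)$ and $R_w(z_t)=Z(z_t)Q(z_t)$. Both $R_w$ and $ZQ$ have degree less than $r$, so they are equal. Hence $\varphi$ is satisfiable.
\end{proof}

Tags turn the dimension of a set of masks into a sharp threshold. Up to dimension $\kappa$, the surviving tags still represent every concept of a smaller class. One further dimension eliminates almost all of them. Random subspaces have this property, as we verify in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:tags}
For every set $H'$ with $2\le|H'|\le2^n$, there are a list $U$ of subspaces of $W$ and a map $\pi:U\to H'$ such that the following hold.
\begin{enumerate}
\item For every subspace $E$ of dimension $\kappa$ and every $h\in H'$, some $v\in U$ has $E\subseteq v$ and $\pi(v)=h$.
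\item Every subspace of dimension greater than $\kappa$ lies in at most $n^2$ members of $U$.
\item $\log|H'|\le\log|U|\le\lambda^8\log|H'|$.
\end{enumerate}
\end{lemma}

\subsection{Nested classes}

Let $A=\lceil16/\eps\rceil$ and $B=\lambda^A$. Let $\ell$ be the largest integer with $(B\lambda^8)^\ell\le n/\lambda$, and put $D=B^\ell$. For $0\le i\le\ell$ we define \emph{level-$i$ classes}. They all have the same concepts $H_i$ and points $X_i$, and each point has a \emph{stage} in $[B^i]$. The entries of the matrix are determined by placing a formula from $\Phi_n$ in each of a number of \emph{slots}.

The level-$0$ class has concepts $H_0=\{0,1\}$ and a single point $x$, of stage $1$, with $h(x)=h$. It has no slots.

For level $i+1$, apply Lemma~\ref{lem:tags} to $H_i$ to obtain $U_i$ and $\pi_i$, and let $H_{i+1}=U_i^B$. A \emph{prefix} is a sequence $p$ of tags from $U_i$ of length $0\le|p|<B$. The points are the triples $(p,x,a)$, where $p$ is a prefix, $x\in X_i$ and $a\in\cI$. Such a point has stage $|p|B^i+\stage(x)$. For each prefix $p$, a level-$(i+1)$ class has a slot holding a formula $\varphi_p$, together with all the slots of its own level-$i$ class $\cC_p$. For a tag $v\in U_i$, let
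\begin{equation}\label{eq:gadget}
G_p(v;x,a)=\one\bigl\{m_{\varphi_p}(\stage(x),a)\subseteq v\bigr\}\cdot\pi_i(v)(x),
\end{equation}
where the last factor is an entry of $\cC_p$. The concept $h=(v_1,\dots,v_B)$ labels points by
\begin{equation}\label{eq:entry}
h(p,x,a)=\one\bigl\{(v_1,\dots,v_{|p|})=p\bigr\}\cdot G_p(v_{|p|+1};x,a).
\end{equation}
By induction $\log|H_i|\le(B\lambda^8)^i\le n/\lambda$, so Lemma~\ref{lem:tags} applies at each level. Also $B^i\le n$, so every stage is a valid color.

\begin{lemma}\label{lem:size}
We have $4n^{1-\eps}\le D\le n$. A level-$\ell$ class has size $N$ with $D\le\log N\le9n/\log\lambda$.
\end{lemma}
\begin{proof}
By the maximality of $\ell$, we have $(B\lambda^8)^\ell>n/\lambda^{A+9}$. The number $D$ is $(B\lambda^8)^\ell$ raised to the power $A/(A+8)\ge1-\eps/2$. This gives the bounds on $D$ for large $n$.

Since $|U_i|\ge|H_i|$, we have $\log|H_\ell|\ge D$. There are at most $|H_{i+1}|$ prefixes at level $i+1$, and $\log|\cI|=3b\log q\le7n/\lambda$. So $\log|X_{i+1}|\le\log|X_i|+8n/\lambda$. As $\ell\le\lambda/\log\lambda$, we get $\log N\le n/\lambda+8\ell n/\lambda\le9n/\log\lambda$.
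\end{proof}

We fill the slots from two distributions that small circuits cannot tell apart. Their existence follows from the standard minimax argument (as in \cite{Imp95}), given in Appendix~\ref{app:omitted}.

\begin{lemma}\label{lem:minimax}
There are distributions $\Yes$ and $\No$, on the satisfiable and unsatisfiable formulas of $\Phi_n$ respectively, such that every circuit $C$ of size at most $2^{\delta n/2}$ has
\[
\Pr_{\varphi\sim\Yes}[C(\varphi)=1]-\Pr_{\varphi\sim\No}[C(\varphi)=1]\le\frac1{8n}.
\]
\end{lemma}

To generate an instance, first fill every slot of a level-$\ell$ class independently from $\No$. Then run $\plant_\ell$ (Algorithm~\ref{alg:plant}), which overwrites some slots with satisfiable formulas, emits a sequence of examples, and returns a concept. This procedure need not be efficient. At any level, we call a class \emph{planted} if it can arise in this way.

\begin{algorithm}[t]
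\caption{$\plant_i$, acting on a level-$i$ class}\label{alg:plant}
\begin{algorithmic}[1]
\IF{$i=0$}
\STATE Emit the unique point. Then draw a uniform bit $y$, emit it as the label, and return the concept $y$.
\ENDIF
\STATE Let $p$ be the empty sequence.
\FOR{$j=1,\dots,B$}
\STATE Draw $\varphi\sim\Yes$ and overwrite $\varphi_p$ with it. Take $E_\varphi$ and $a_1,\dots,a_n$ from Lemma~\ref{lem:masks}.
\STATE Run $\plant_{i-1}$ on $\cC_p$. Whenever it emits a point $x$, emit $(p,x,a_{\stage(x)})$ instead, with the same label. Let $h$ be the concept it returns.
\STATE Append to $p$ the first tag $v\in U_{i-1}$ with $E_\varphi\subseteq v$ and $\pi_{i-1}(v)=h$.
\ENDFOR
\STATE Return $p$, which is now a concept in $H_i$.
\end{algorithmic}
\end{algorithm}

The required tag $v$ exists by Lemma~\ref{lem:tags}. By induction on the level, the returned concept is consistent with all emitted examples: both indicators in \eqref{eq:gadget} and \eqref{eq:entry} equal $1$, and the remaining factor is $h(x)$. In total, $\plant_\ell$ emits $D$ examples and overwrites $B+B^2+\dots+B^\ell\le2D$ distinct slots.

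\subsection{Planted classes have small dimension}

By Theorem~\ref{thm:littlestone}, we can bound Littlestone dimensions by describing learners with unlimited time. For a set $T$ of stages, let $\cC|_T$ be the class $\cC$ restricted to the points of those stages. We view $G_p$ as a class with concepts $v\in U_i$ and points $(x,a)$, where $(x,a)$ has the stage of $x$. Put $\gamma=\kappa+1+2\lambda$.

\begin{lemma}\label{lem:gadget}
For every set $T$ of stages, $\Ld(G_p|_T)\le\gamma+\Ld(\cC_p|_T)$. If $\varphi_p$ is unsatisfiable, then also
\[
\Ld(G_p)\le\gamma+r\cdot\max_t\Ld(\cC_p|_{\{t\}}).
\]
\end{lemma}
\begin{proof}
Let $v$ be the target tag. The learner maintains a subspace $E\subseteq v$, initially $\{0\}$. While $\dim E\le\kappa$, it treats a point $(x,a)$ with mask $m$ as follows.
\begin{itemize}
\item If $m\not\subseteq E$, it predicts $0$. A mistake shows that $m\subseteq v$, and the learner replaces $E$ by $E+m$. There are at most $\kappa+1$ such mistakes.
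\item If $m\subseteq E$, the label is $\pi_i(v)(x)$. The learner passes $x$ to an optimal learner for $\cC_p|_T$.
\end{itemize}
Once $\dim E>\kappa$, at most $n^2$ tags contain $E$, and halving makes at most $2\lambda$ further mistakes. This proves the first bound.

For the second bound, pass $x$ instead to a separate optimal learner for its stage. The subspace $E$ only grows, so the masks of all the points passed on lie in a single subspace of dimension at most $\kappa$. By Lemma~\ref{lem:masks}, fewer than $r$ of these learners are ever used.
\end{proof}

An unsatisfiable formula thus confines the adversary to a few stages. A single stage is simple, whatever the formulas are.

\begin{lemma}\label{lem:stage}
Every level-$i$ class $\cC$ has $\Ld(\cC|_{\{t\}})\le1+i(\gamma+1)$ for every stage $t$.
\end{lemma}
\begin{proof}
This is clear at level $0$. At level $i+1$, the points $(p,x,a)$ of a given stage all have the same $|p|$ and the same $\stage(x)$. Predict $0$ until the first positive label. By \eqref{eq:entry}, this reveals the target's prefix $p$ of that length. From then on, points with other prefixes have label $0$. Points with prefix $p$ cost at most $\gamma+1+i(\gamma+1)$ mistakes, by the first bound of Lemma~\ref{lem:gadget} and induction.
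\end{proof}

The crucial point in the next proof is that the learner pays for a satisfiable formula only once per level, at the place where the target leaves the planted concept. The dimension therefore grows additively with the level, while the number of stages grows by a factor of $B$.

\begin{lemma}\label{lem:planted}
Every planted level-$\ell$ class has Littlestone dimension at most $\lambda^{A+15}$.
\end{lemma}
\begin{proof}
Let $d_i$ be the largest dimension of a planted level-$i$ class, so $d_0=1$. Put $\rho=1+\ell(\gamma+1)$. Consider a planted class of level $i+1$, and let $h^*$ be the concept returned by $\plant_{i+1}$. If $p$ is a prefix of $h^*$, then $\cC_p$ is planted. Otherwise $\varphi_p$ is unsatisfiable.

Our learner knows $h^*$, while the target is an arbitrary concept $h$. The learner maintains a prefix $\bar p$ of $h$, initially empty. It treats a point $(p,x,a)$ according to four cases.
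\begin{enumerate}
\item \emph{$p$ is a proper prefix of $\bar p$.} Then tag number $|p|+1$ of $h$ is known, and so is the label.
\item \emph{$p$ is not a prefix of $\bar p$.} Predict $0$. A mistake shows that $p$ is a prefix of $h$, necessarily longer than $\bar p$, and we set $\bar p=p$. This happens at most $B-1$ times.
\item \emph{$p=\bar p$, and $p$ is not a prefix of $h^*$.} Use an optimal learner for $G_p$. By Lemmas~\ref{lem:gadget} and~\ref{lem:stage} it makes at most $\gamma+r\rho$ mistakes. At most $B-1$ prefixes fall under this case.
\item \emph{$p=\bar p$, and $p$ is a prefix of $h^*$.} Predict $h^*(p,x,a)$ until the first mistake with this prefix, and then use an optimal learner for $G_p$. That first mistake shows that $h$ and $h^*$ first differ in position $|p|+1$. So it occurs for at most one prefix. By Lemma~\ref{lem:gadget}, this case costs at most $1+\gamma+d_i$ mistakes in total.
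\end{enumerate}
Summing the cases gives $d_{i+1}\le d_i+B(1+\gamma+r\rho)$. For large $n$ we have $\gamma+1\le5\lambda^6$ and $\ell+1\le\lambda$, so $\rho\le5\lambda^7$. Hence $d_\ell\le1+21\ell B\lambda^{13}\le\lambda^{A+15}$.
\end{proof}

\subsection{Efficient learners err often}

We can now complete the lower bound with a hybrid argument.

\begin{proof}[Proof of Theorem~\ref{thm:lower}]
Fix a polynomial-time learner, clocked so that it obeys its time bound on all inputs. Generate a planted level-$\ell$ class, give its matrix to the learner, and present the emitted examples $(x_1,y_1),\dots,(x_D,y_D)$ in order. Fix a round $t$. We claim that the learner predicts $y_t$ correctly with probability at most $3/4$.

Let $J\le2D$ be the number of slots that $\plant_\ell$ overwrites, and let $J_t$ be the number overwritten before $x_t$ is emitted. For $J_t\le j\le J$, define \emph{experiment $j$} as follows. Run $\plant_\ell$ as usual, but build the matrix from only its first $j$ overwrites. All other slots keep their original formulas from $\No$. Give the learner this matrix, the first $t-1$ examples, and $x_t$. Let $s_j$ be the probability that it predicts $y_t$.

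Experiment $J$ is the real one. In experiment $J_t$, everything the learner sees is determined before the uniform bit $y_t$ is drawn, so $s_{J_t}=1/2$.

Now let $j>J_t$. Condition on all random choices that $\plant_\ell$ makes before drawing its $j$-th formula. These determine the first $j-1$ overwrites, the first $t$ examples (including $y_t$), and the slot $\sigma$ that is overwritten next. Condition also on the original formulas in all slots other than $\sigma$, and on the learner's coins. Experiments $j$ and $j-1$ now differ only in the formula in slot $\sigma$, which is distributed as $\Yes$ in the former and as $\No$ in the latter.

Consider the circuit that takes this formula as input, builds the matrix from \eqref{eq:gadget} and \eqref{eq:entry}, runs the learner for $t$ rounds, and reports whether it predicts $y_t$. The conditioned data, the maps $\pi_i$, and a basis for each tag are hard-wired. Each entry needs at most $\ell$ subspace inclusion tests, each of cost $\poly(n)$. By Lemma~\ref{lem:size}, the circuit has size $\poly(N,n)=2^{o(n)}$, which is below $2^{\delta n/2}$ for large $n$. Lemma~\ref{lem:minimax} gives $s_j-s_{j-1}\le1/(8n)$. Therefore
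\[
s_J\le\frac12+\frac{2D}{8n}\le\frac34,
\]
as claimed.

The expected number of mistakes is thus at least $D/4$. By averaging, this also holds for some fixed planted class and its sequence of examples, with the expectation now only over the learner's coins. The returned concept serves as the target. By Lemma~\ref{lem:size},
\[
D/4\ge n^{1-\eps}\ge(\log N)^{1-\eps}.
\]
Finally, $\log N\ge D\ge\sqrt n$, so $N$ grows with $n$ and $\lambda\le3\log\log N$. For large $n$, Lemma~\ref{lem:planted} gives
\[
d\le(3\log\log N)^{A+15}\le(\log\log N)^{A+16}\le(\log\log N)^{25/\eps},
\]
where the last step uses $\eps\le1/2$.
\end{proof}

Our two theorems describe the value of a certificate supplied by the adversary. In \cite{ACS24}, a handful of aborts settle the one unknown number that the learner needs. In Algorithm~\ref{alg:main}, $\poly(d)\cdot d^*$ aborts are enough to exhaust the class. In a planted class, each certificate only leads the learner to the next hard formula, and essentially that many are unavoidable.

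Some gaps remain. As a function of $d$ alone, we have placed the best polynomial-time mistake bound between $2^{d^{\Omega(1)}}$ and $O(d^32^d)$. We made no effort to optimize the exponent in the lower bound, and we do not know whether $2^{o(d)}$ is attainable. We also do not know how far the factor $d^3$ can be reduced, or whether the lower bound follows from the uniform version of ETH. Our reduction needs advice because it must play the adversary, which requires satisfying assignments for the earlier formulas.

\appendix

\section{Omitted Proofs}\label{app:omitted}

\subsection{Proof of Lemma~\ref{lem:tags}}

Let $\tau$ be the least integer such that $K=q^\tau$ is at least $n^2|H'|$. Then $K\le qn^2|H'|$. For each $h\in H'$, draw $n^2K^\kappa$ independent, uniformly random linear maps $W\to\F^\tau$. Add their kernels to $U$, and let $\pi$ send them to $h$. A fixed subspace of dimension $e$ lies in each kernel independently with probability $K^{-e}$.

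For large $n$, the number of subspaces of $W$ of dimension at most $\kappa+1$ is at most
\[
q^{(\kappa+1)(\kappa+n)}\le2^{n\lambda^8}.
\]
The first property fails for a given pair $(E,h)$ with probability $(1-K^{-\kappa})^{n^2K^\kappa}\le\exp(-n^2)$. For the second property, it is enough to consider subspaces of dimension exactly $\kappa+1$. The number of tags containing a given one is a sum of independent indicators with mean $n^2|H'|/K\le1$. It is therefore at least $n^2$ with probability at most $1/(n^2)!\le2^{-n^2}$. By a union bound, the probability that either property fails is at most $2^{n\lambda^8}(2^n+1)2^{-n^2}<1$.

Finally, $|U|=n^2|H'|K^\kappa\ge|H'|$. Since $\log|H'|\ge1$, for large $n$ we have
\[
\log|U|\le(\kappa+1)\log K\le5\lambda^6\bigl(4\lambda+\log|H'|\bigr)\le\lambda^8\log|H'|.
\]
This gives the third property. \qed

\subsection{Proof of Lemma~\ref{lem:minimax}}

Let $\eta=1/(8n)$. Consider the finite zero-sum game in which the minimizer picks a satisfiable $\varphi\in\Phi_n$ and an unsatisfiable $\psi\in\Phi_n$, the maximizer picks a circuit $C$ of size at most $2^{\delta n/2}$, and the payoff is $C(\varphi)-C(\psi)$. If the value is at most $\eta$, take $\Yes$ and $\No$ to be the two marginals of an optimal strategy for the minimizer.

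Otherwise, by the minimax theorem, some distribution over circuits has $\mathbb{E}[C(\varphi)]-\mathbb{E}[C(\psi)]>\eta$ for every such pair. So there is a threshold $\mu$ such that the acceptance probability exceeds $\mu+\eta/2$ on every satisfiable formula and is below $\mu-\eta/2$ on every unsatisfiable one. We have $|\Phi_n|\le(2n)^{3n}$. By Hoeffding's inequality and a union bound, some sample of $O(\eta^{-2}n\log n)$ circuits estimates all these probabilities to within $\eta/2$. Comparing the sample average with $\mu$ then decides satisfiability on $\Phi_n$. This is a circuit of size $\poly(n)\,2^{\delta n/2}<2^{\delta n}$, contradicting the choice of $n$. \qed

\end{document}
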